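\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\newcommand{\g}{\mathfrak g}\newcommand{\one}{\mathbf 1}\newcommand{\qq}{\mathsf q}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
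\DeclareMathOperator{\Op}{Op}\newcommand{\id}{\mathrm{id}}

\title{Vertex operator algebras for small quantum groups\\ at all roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the representation category of every factorisable ribbon small quantum group of type $A$, at any root of unity, is ribbon-equivalent to the category of all modules of a simple, self-dual, $C_2$-cofinite vertex operator algebra. This includes Lusztig's Hopf algebras at odd roots of unity and all Galois conjugates of the quasi-Hopf algebra for the triplet. The proof also covers types $D$ and $E$, given the Kazhdan--Lusztig equivalence for affine Lie algebras at all negative rational levels.

The vertex operator algebras are obtained by running the Euclidean algorithm on the level of an affine algebra. Each step replaces a non-conformal subalgebra along a braided tensor functor. We prove that such a replacement controls all weak modules of the result.
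\end{abstract}

\tableofcontents

\section{Introduction}

We construct a family of non-rational $C_2$-cofinite vertex operator algebras (VOAs) $\cW_x$, labelled by a simply-laced simple Lie algebra $\g$ and a rational number $x>0$. They realise the small quantum groups for $\g$ at
\[
 q=e^{-\pi i x}.
\]
We first describe the problem they solve, and then the algebras themselves.

The modules of a simple, self-dual, $\NN$-graded, $C_2$-cofinite VOA form a modular tensor category, which need not be semisimple \cite{McR}. The reconstruction problem asks which modular tensor categories occur in this way; see \cite{EG} for the semisimple case and \cite{CGan} for the logarithmic setting. The basic non-semisimple examples come from small quantum groups, and for these the logarithmic Kazhdan--Lusztig correspondence \cite{FGST,FT} proposes an answer at the single root of unity $e^{\pi i/p}$ of order $2p$. For $s\ell(2)$, Creutzig, Gainutdinov and Runkel \cite{CGR} found the relevant quasi-Hopf algebra and conjectured that it describes the triplet VOA $\cW(p)$. This was proved in \cite{GN,CLR}. For higher rank see \cite{GLO,Su,Le}.

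These works do not reach the other primitive roots of unity. Apart from special series, such as the one conjecturally attached to the super-triplet \cite{AM}, we know of no candidate VOA for them in the literature. Even the category $\Rep\cW(p)$ with its braiding reversed falls outside their scope.

\medskip

Let $Q\subset P$ be the root and weight lattices of $\g$, and let $G$ be a connected algebraic group with Lie algebra $\g$. Write $\Rep G_q$ for the category of finite-dimensional modules of Lusztig's quantum group which are graded by the character lattice of $G$. Its braiding is defined using $q^{(\lambda,\mu)}:=e^{-\pi i x(\lambda,\mu)}$. Every root of unity, with every choice of fractional powers, is obtained from some $x$. As ribbon twist we allow the standard one multiplied by any character $P/Q\to\{\pm1\}$.

The maximal Tannakian subcategory of transparent objects in $\Rep G_q$ is $\Rep\check G$ for a dual group $\check G$. The de-equivariantisation
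\begin{equation}\label{eq:small}
 \Rep u_q(G):=\mathrm{Vect}\otimes_{\Rep\check G}\Rep G_q
\end{equation}
is the representation category of a finite-dimensional quasi-Hopf algebra, the \emph{small quantum group} \cite{AG,N2}. We call $u_q(G)$ \emph{modular} if the twist descends to \eqref{eq:small} and the braiding there is non-degenerate. For the standard twist this holds, for instance, whenever $G$ is simply connected and $q$ has even order \cite{N2}.

Our proofs use the Kazhdan--Lusztig equivalence between affine Lie algebras at negative rational level and quantum groups, stated as (KL) in Section~\ref{sec:KL}. It is a theorem at all such levels in type $A$. In types $D$ and $E$ the published proof can exclude levels with small numerator, and there we keep it as a hypothesis. The main result is:

\begin{theorem}\label{thm:main}
Let $\g=s\ell(n)$, or let $\g$ be of type $D$ or $E$ and assume \textup{(KL)}. Let $q$ be any root of unity for which $u_q(G)$ is modular. Then there is a simple, self-dual, $C_2$-cofinite VOA $V$ such that
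\[
 \Rep V\;\cong\;\Rep u_q(G)
\]
as $\CC$-linear ribbon categories.
\end{theorem}

Here $\Rep V$ is the category of \emph{all} grading-restricted generalised $V$-modules. The descriptions of \eqref{eq:small} in \cite{AG,N1,N2} give two special cases.

\begin{corollary}
Each of the following is ribbon-equivalent to $\Rep V$ for a simple, self-dual, $C_2$-cofinite VOA $V$:
\begin{enumerate}
\item the representations of Lusztig's finite-dimensional Hopf algebra $u_q(s\ell(n))$, for any $q$ of odd order prime to $n$;
\item the representations of any Galois conjugate of the quasi-Hopf algebra of \cite{CGR}. In particular, by \cite{GN}, this applies to $\Rep\cW(p)$ with inverse braiding and twist.
\end{enumerate}
\end{corollary}

We now turn to the algebras $\cW_x$. They depend only on $x$ modulo $\ZZ$, and $\cW_1=\CC$. Let $x=a/b\in(0,1)$ be in lowest terms, and define integers
\begin{equation}\label{eq:chain}
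 1=p_0<p_1<\dots<p_k\quad\text{by}\quad p_k=b,\quad p_{k-1}=b-a,\quad p_i\mid p_{i-1}+p_{i+1}\quad(0<i<k).
\end{equation}
Let $r$, $h^\vee$ and $\rho$ be the rank, the Coxeter number and the Weyl vector of $\g$, and let $d(\nu)=\prod_{\alpha>0}(\nu,\alpha)/(\rho,\alpha)$.

\begin{theorem}\label{thm:W}
For $\g$ as in Theorem~\ref{thm:main} and $x\in(0,1)$, the VOA $\cW_x$ is simple, self-dual, of CFT type, $C_2$-cofinite and not rational. Its central charge and character are
\begin{align}
 c&=\sum_{i=1}^k\Big(r-h^\vee\dim\g\,\frac{(p_i-p_{i-1})^2}{p_{i-1}p_i}\Big),\label{eq:c}\\
 \operatorname{tr}\qq^{L_0-c/24}&=\frac1{\eta(\qq)^{kr}}\sum_{\nu_0,\dots,\nu_{k-1}\in\rho+Q}d(\nu_0)\prod_{i=1}^k\qq^{\,|p_{i-1}\nu_i-p_i\nu_{i-1}|^2/(2p_{i-1}p_i)},\qquad\nu_k=\rho.\label{eq:ch}
\end{align}
\end{theorem}

The VOA in Theorem~\ref{thm:main} is obtained from $\cW_x$ by tensoring with lattice VOAs and taking simple current extensions. This only adjusts the Cartan part of the quantum group. To match the twist we may have to shift the conformal vector of the lattice factors, so we do not claim that $V$ itself is of CFT type.

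\begin{remark}
For $\g=s\ell(2)$ and $b=5$ one finds
\[
\begin{array}{c|cccc}
x&4/5&3/5&2/5&1/5\\\hline
(p_i)&(1,5)&(1,2,5)&(1,3,5)&(1,2,3,4,5)\\
c&-91/5&-32/5&-38/5&-4/5
\end{array}
\]
In general $k=1$ means $q^2=e^{2\pi i/b}$. Then \eqref{eq:ch} is the character of the triplet or Feigin--Tipunin algebra. We neither use nor claim an isomorphism with these algebras. The subject of this paper is $k\ge2$, which accounts for all other roots of unity.
\end{remark}

The construction is as follows. Let $V^x$ be the affine VOA at level $-h^\vee-1/x$, let $\cC_x$ be its Kazhdan--Lusztig category, and let $V_Q$ be the root lattice VOA. There are two moves:
\begin{equation}\label{eq:moves}
 \cC_{x}\;\cong\;\cC_{x-1}\ \text{ up to a cocycle}\quad(x>1),\qquad\qquad
 V^x\otimes V_Q\;\supset\;V^{x/(1-x)}\quad(x<1).
\end{equation}
On $x=a/b$ they act as the Euclidean algorithm, and so they end at $x=1$. There $\cC_x$ is, up to a cocycle, the representation category of a group, and it has a fibre functor to $\Rep\CC$. We then retrace our steps. At each move of the second kind we already have a braided tensor functor from modules over the subalgebra to modules over a $C_2$-cofinite VOA. Applying it to $V^x\otimes V_Q$ gives the next VOA. The right adjoint of the functor turns an arbitrary weak module of the new VOA into a module of $V^x\otimes V_Q$. This proves $C_2$-cofiniteness and determines the representation category at the same time (Theorem~\ref{thm:replace}).

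Several ingredients have earlier sources. The moves \eqref{eq:moves} are the $SL(2,\ZZ)$-action familiar from S-duality at generic level \cite{CGai,FG}. The second one is the coset realisation of $W$-algebras \cite{ACL,ACF}. For versions of the first one see \cite{KW,Mo}. Transporting \emph{conformal} extensions along braided \emph{equivalences} is the method of \cite{HKL,CKM1,CKM2,CGR}. Our subalgebras are not conformal, our functors are not equivalences, and we use no representation theory of the commutant.

\subsubsection*{Outlook}

\noindent$\bullet$ If $\g$ is not simply laced, the first move only shifts $x$ by the lacing number, and the algorithm can get stuck. A further move would be needed.

\smallskip\noindent$\bullet$ We do not determine generators for $\cW_x$. Formula \eqref{eq:ch} suggests a free field realisation in a lattice VOA of rank $kr$.

\subsubsection*{Organisation of the paper}

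Section~\ref{sec:op} expresses vertex operators and the Jacobi identity in terms of the braided category of a subalgebra. Section~\ref{sec:replace} proves the replacement theorem. In Section~\ref{sec:W} we construct $\cW_x$ and compute its character, and in Section~\ref{sec:proof} we deduce Theorems~\ref{thm:main} and~\ref{thm:W}. Appendix~\ref{app} contains the computation behind the first move.

\section{Operations and braided tensor functors}\label{sec:op}

In this section we show that vertex operators can be transported along a braided tensor functor, and back along its right adjoint.

\subsection{Conventions}\label{sec:conv}

A VOA is $\ZZ$-graded and bounded below, with finite-dimensional weight spaces. It is of \emph{CFT type} if it is $\NN$-graded with $V_0=\CC\one$. It is \emph{strongly finite} if in addition it is simple, self-dual and $C_2$-cofinite. Modules are grading-restricted generalised modules, unless they are called weak. We write $X_{[h]}$ for the generalised $L_0$-eigenspaces of $X$, $\pi_h$ for the projections onto them, and $h(X)$ for the least real part of a weight of $X$.

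A strongly finite VOA $V$ has finitely many simple modules, all its modules have finite length, and each weak module is a union of modules \cite{ABD,Mi1,H1}. If $V$ is simple, self-dual, $\NN$-graded and $C_2$-cofinite, then $\Rep V$ is modular, that is, a finite ribbon category whose only transparent objects are multiples of the unit \cite[Thm.\,4.5]{McR}.

A \emph{vertex category} for a simple VOA $A$ is a full subcategory $\cA\subset\Rep A$ of $C_1$-cofinite modules of finite length, closed under finite sums and subquotients, which the construction of \cite{HLZ} makes into a ribbon category with unit $A$ and twist $\theta=e^{2\pi iL_0}$. An example is $\Rep V$ for strongly finite $V$. We write $\Ind\cA$ for the category of weak modules which are unions of objects of $\cA$.

Tensor functors are $\CC$-linear, exact and strong monoidal. A tensor functor $F\colon\cA\to\cV$ extends to an exact functor $\Ind\cA\to\Ind\cV$ preserving colimits. The extension has a right adjoint $I$, with counit $\varepsilon_N\colon FIN\to N$. We call $F$ \emph{dominant} if each object of $\cV$ is a quotient of some $FX$. In this case every $\varepsilon_N$ is surjective.

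For a vector space $H$, let $H\{z\}$ be the space of \emph{finite} sums of series $z^s(\log z)^jf$ with $s\in\CC$, $j\in\NN$ and $f\in H[[z]]$. We set
\[
 z_0=z_1-z_2,\qquad R=\CC[z_1,z_2,(z_0z_1z_2)^{-1}],\qquad\Omega=\{(z_1,z_2)\mid z_0z_1z_2\ne0\}.
\]
We use the following properties of a vertex category, see \cite{HLZ} and \cite[Sec.\,3]{CKM1}.

\smallskip\noindent\textbf{(V1)} There are natural intertwining operators $\cY_{X,Y}\colon X\otimes Y\to(X\boxtimes Y)\{z\}$ whose coefficients span $X\boxtimes Y$. Any intertwining operator from $X\otimes Y$ to $N\in\Ind\cA$ is $f\circ\cY_{X,Y}$ for a unique $f\in\Hom(X\boxtimes Y,N)$. (Its image is $C_1$-cofinite by \cite{Mi2,CMY}, and hence lies in $\cA$.) The unit constraint $l$ and the braiding $c$ satisfy
\[
 l\circ\cY_{A,X}=Y_X,\qquad c\circ\cY_{X,Y}(u,z)v=e^{zL_{-1}}\cY_{Y,X}(v,e^{\pi i}z)u .
\]

\noindent\textbf{(V2)} For $u\in X$, $v\in Y$, $w\in Z$ the three composites of these operators,
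\[
 \Phi_1=\cY(u,z_1)\cY(v,z_2)w,\quad\Phi_2=\cY(v,z_2)\cY(u,z_1)w,\quad\Phi_3=\cY(\cY(u,z_0)v,z_2)w,
\]
converge absolutely in each weight space for $|z_1|>|z_2|>0$, for $|z_2|>|z_1|>0$ and for $|z_2|>|z_0|>0$, respectively. Identify their targets with $T=X\boxtimes(Y\boxtimes Z)$ using the associator and the braiding. Then they are expansions of one multivalued function $\Phi(u,v,w)$ on $\Omega$, along paths which do not depend on $\cA$. The monodromy of $\Phi$ is the action of the pure braid group $\pi_1(\Omega)$ on $T$.

\subsection{The symbol of an operation}

\begin{definition}
Let $M_1,M_2,N\in\Ind\cA$. An \emph{operation} is a linear map $\cY\colon M_1\otimes M_2\to N\{z\}$ which satisfies the Jacobi identity of an $A$-intertwining operator. The $L_{-1}$-derivative property is not required. The space of operations is denoted by $\Op(M_1,M_2;N)$.
\end{definition}

\begin{lemma}\label{lem:symbol}
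For $X,Y\in\cA$ and $N\in\Ind\cA$, the map $\varphi\mapsto\varphi(z)\,\cY_{X,Y}(-,z)$ is a bijection $\Hom(X\boxtimes Y,N)\{z\}\to\Op(X,Y;N)$.
\end{lemma}

\begin{proof}
Each $\varphi$ clearly gives an operation. Conversely, given $\cY$, define maps $J_{s,j}\colon X\otimes Y\to\prod_hN_{[h]}$ by expanding, in each $N_{[h]}$ separately,
\[
 z^{-L_0}\,\cY(z^{L_0}u,z)\,z^{L_0}v=\sum_{s,j}J_{s,j}(u\otimes v)\,z^s(\log z)^j .
\]
The Jacobi identity is homogeneous, so the conjugation by $z^{L_0}$ turns it into the Jacobi identity at $z=1$. The latter therefore holds for each $J_{s,j}$. For homogeneous $u,v$, the vector $\pi_hJ_{s,j}(u\otimes v)$ comes from the power $z^{s+h-\mathrm{wt}\,u-\mathrm{wt}\,v}$ in $\cY$, and so it vanishes for $\mathrm{Re}\,h\ll0$. Thus $J_{s,j}$ is a $P(1)$-intertwining map, that is, the value at $z=1$ of an intertwining operator. By (V1), $J_{s,j}=\varphi_{s,j}\circ\cY_{X,Y}(-,1)$ for a unique morphism $\varphi_{s,j}$. Hence $\varphi=\sum\varphi_{s,j}z^s(\log z)^j$ is the unique formal series for which $\cY=\varphi\,\cY_{X,Y}$ holds in each weight space.

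For $t=\pi_h\cY_{X,Y}(u,1)v$ we have $\varphi(z)z^{L_0}t=\pi_h\cY(z^{L_0}u,z)z^{L_0}v\in N\{z\}$. These $t$ span the finite-dimensional space $(X\boxtimes Y)_{[h]}$, so $\varphi(z)t\in N\{z\}$ for every $t\in X\boxtimes Y$. As $X\boxtimes Y$ is finitely generated, $\varphi\in\Hom(X\boxtimes Y,N)\{z\}$.
\end{proof}

We call $\varphi$ the \emph{symbol} of $\cY$. An operation on $M_1\otimes M_2$ is thus a compatible family of symbols, one for each pair of subobjects $X\subset M_1$, $Y\subset M_2$ in $\cA$. From (V1) we read off that
\begin{equation}\label{eq:rules}
\begin{aligned}
 \partial_z\cY(u,z)v-\cY(L_{-1}u,z)v&\quad\text{has symbol}\quad\partial_z\varphi(z),\\
 e^{zL_{-1}}\cY(v,e^{\pi i}z)u&\quad\text{has symbol}\quad\varphi(e^{\pi i}z)\circ c .
\end{aligned}
\end{equation}

Let $F\colon\cA\to\cV$ be a braided tensor functor between vertex categories. Applying $F$ to the coefficients of the symbols of $\cY\in\Op(M_1,M_2;M)$ defines $F\cY\in\Op(FM_1,FM_2;FM)$. By adjunction, for $N\in\Ind\cV$ we get a bijection
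\begin{equation}\label{eq:adj}
 \Op(M_1,M_2;IN)\xrightarrow{\ \sim\ }\Op(FM_1,FM_2;N),\qquad\cY\mapsto\varepsilon_N\circ F\cY .
\end{equation}

\subsection{The Jacobi identity}

We call $(g_1,g_2,g_3)\in H\{z_1\}\{z_2\}\times H\{z_2\}\{z_1\}\times H\{z_2\}\{z_0\}$ a \emph{Jacobi triple} if the $g_i$ are the three standard expansions $\iota_if$ of a single finite sum
\[
 f=\sum z_2^s(\log z_2)^jf_{s,j},\qquad f_{s,j}\in H[[z_1,z_2]][(z_0z_1z_2)^{-1}].
\]
Jacobi triples form an $R$-module. They are preserved by linear maps, and the product of two of them under a bilinear map is again one.

We say that six operations \emph{satisfy the Jacobi identity} if
\begin{equation}\label{eq:six}
 \cY_1(u,z_1)\cY_1'(v,z_2)w,\qquad\cY_2(v,z_2)\cY_2'(u,z_1)w,\qquad\cY_3(\cY_3'(u,z_0)v,z_2)w
\end{equation}
is a Jacobi triple for all $u,v,w$. Here the three composites have the same inputs and the same target $M\in\Ind\cA$. For vertex algebras, weak modules and intertwining operators this is the usual reformulation of the Jacobi identity as commutativity and associativity, cf.\ \cite{FHL}.

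Fix $X,Y,Z\in\cA$, let $T$ be as in (V2), and put $E=\End(T)$. The next lemma splits $\Phi$ into a categorical factor and a single-valued one.

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item There is a multivalued holomorphic function $S=z_2^C\,S_0(z_1/z_2)$ on $\Omega$, with $C\in E$ and values in $E^\times$, such that $S^{\pm1}$ have moderate growth and the monodromy of $S$ is left multiplication by the pure braid action.
\item For any such $S$, the function $\Psi(u,v,w)=S^{-1}\Phi(u,v,w)$ lies in $T[[z_1,z_2]][(z_0z_1z_2)^{-1}]$. For each $h$, the components $\pi_h\Psi(u,v,w)$ generate the $R$-module $T_{[h]}\otimes R$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textsl{Part 1:} The coordinates $(z_2,z_1/z_2)$ identify $\Omega$ with $\CC^\times\times(\mathbb P^1\setminus\{0,1,\infty\})$. The loop in the first factor is central. Let $C$ be a polynomial in its image such that $e^{2\pi iC}$ equals this image. On the second factor, the Riemann--Hilbert correspondence \cite{De} gives an algebraic $E^\times$-bundle with regular connection and the prescribed monodromy. The group $E^\times$ is an extension of a product of general linear groups by a unipotent group, and the base is the spectrum of a principal ideal domain. So the bundle is trivial. Comparing a trivialisation with a flat section gives $S_0$.

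\textsl{Part 2:} Each $\pi_h\Psi$ is single-valued and of moderate growth, so it lies in $T_{[h]}\otimes R$. The inner operators in $\Phi_1,\Phi_2,\Phi_3$ are lower truncated. Hence the pole orders of $\pi_h\Psi$ along $z_2=0$, $z_1=0$ and $z_0=0$ are bounded independently of $h$. By homogeneity, the homogeneous parts of $\pi_h\Psi$ have degree at least $\mathrm{Re}\,h-\mathrm{const}$. This proves the first claim.

Suppose a functional on $T_{[h]}$ kills all $\pi_h\Phi(u,v,w)$ at one point of the universal cover of $\Omega$. Replacing $u,v$ by $L_{-1}^mu,L_{-1}^nv$ shows that it kills all their derivatives there. It then kills all coefficients of $\pi_h\Phi_1$, and so it is zero by (V1). Thus the $\pi_h\Psi(u,v,w)$ span $T_{[h]}$ at every point of $\Omega$, and Nakayama's lemma gives the second claim.
\end{proof}

\begin{proposition}\label{prop:transport}
Let $F\colon\cA\to\cV$ be a braided tensor functor between vertex categories, and consider operations as in \eqref{eq:six} with target $M$.
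\begin{enumerate}
\item If they satisfy the Jacobi identity, so do their images under $F$.
\item If $M=IN$, they satisfy the Jacobi identity if and only if their images under $F$, followed by $\varepsilon_N$, do.
\item Let $M\in\cA$. Suppose the first and third composites converge absolutely in each weight space, in the regions given in \textup{(V2)}, and agree for $|z_1|>|z_2|>|z_0|>0$ on the branches defining the associator. Then the same holds for their images under $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Restrict the inputs to subobjects $X,Y,Z$ in $\cA$ and put $H=\Hom(T,M)$. By Lemma~\ref{lem:symbol} and naturality, the composites \eqref{eq:six} are $g_i\Phi_i(u,v,w)$, where the $g_i$ are series with coefficients in $H$. For example, $g_1=\varphi_1(z_1)\circ(\id\boxtimes\varphi_1'(z_2))$. Let $S_i$ be the three expansions of $S$, so that
\begin{equation}\label{eq:split}
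 g_i\Phi_i(u,v,w)=(g_iS_i)\cdot\iota_i\Psi(u,v,w).
\end{equation}
Conversely, by Lemma~\ref{lem:S} any $t\in T_{[h]}$ can be written as $\sum_jr_j\,\pi_h\Psi(u_j,v_j,w_j)$ with $r_j\in R$. Elements of $H$ commute with $\pi_h$, so
\begin{equation}\label{eq:invert}
 (g_iS_i)\,t=\sum_j\iota_i(r_j)\;\pi_h\big(g_i\Phi_i(u_j,v_j,w_j)\big).
\end{equation}

We claim that the Jacobi identity holds on $X\otimes Y\otimes Z$ if and only if $(g_iS_i)_i$ is a Jacobi triple. The `if' part follows from \eqref{eq:split}. For the converse, \eqref{eq:invert} shows that $(g_iS_it)_i$ is a Jacobi triple for every $t$. Evaluation on generators $t_1,\dots,t_m$ of $T$ embeds $H$ in $M^m$. Applying a linear retraction $M^m\to H$ proves the claim.

Since $F$ is braided monoidal, the series attached to the images of the operations are the $F(g_i)$, and $F(S)$ is a valid choice in Lemma~\ref{lem:S} for $FX,FY,FZ$. The criterion in $\cV$ is therefore the image of the criterion in $\cA$ under the linear map $H\to\Hom(FT,FM)$. This proves part 1. For part 2 use the linear map $\Hom(T,IN)\to\Hom(FT,N)$, which is bijective.

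In part 3 the space $H$ is finite-dimensional. By \eqref{eq:invert}, $g_1S_1$ and $g_3S_3$ converge absolutely and agree on the overlap. The same is then true of $F(g_1S_1)$ and $F(g_3S_3)$. Now use \eqref{eq:split} in $\cV$, where each $\pi_h\Psi$ is a rational function.
\end{proof}

\section{Replacing a subalgebra}\label{sec:replace}

Let $B$ be a simple self-dual VOA of CFT type. Let $A\subset B$ be a simple vertex subalgebra with its own conformal vector $\omega^A$, such that $\omega^c=\omega^B-\omega^A$ is a Virasoro vector commuting with $A$. Its modes $L^c_n$ are $A$-module maps. For a $B$-module $M$, let $M^{[s]}$ be the generalised eigenspaces of $L_0^c$. Let $\cA$ and $\cB$ be vertex categories for $A$ and $B$. We assume:
\begin{itemize}
\item[(R1)] A weak $B$-module which lies in $\Ind\cA$ as an $A$-module lies in $\Ind\cB$.
\item[(R2)] For $M\in\cB$, all $M^{[s]}$ lie in $\cA$, and only finitely many of them with $\mathrm{Re}\,s$ below a given bound are non-zero. Moreover $B^{[0]}=A$.
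\end{itemize}
We call a tensor functor $F$ between vertex categories \emph{good on $X$} if $\theta_{FX}=F(\theta_X)$ and $h(FX)\ge h(X)$.

\begin{theorem}\label{thm:replace}
Let $V$ be strongly finite, and let $F\colon\cA\to\Rep V$ be a dominant braided tensor functor which is good on all $B^{[s]}$.
\begin{enumerate}
\item $\tV=FB$ is a strongly finite VOA of central charge $c_V+c_B-c_A$.
\item $M\mapsto FM$ is a dominant braided tensor functor $\cB\to\Rep\tV$, and $L_n$ acts on $FM$ as $L_n^V+F(L_n^c)$. This functor is good on $M$ if $F$ is good on all $M^{[s]}$.
\end{enumerate}
\end{theorem}

\begin{proof}~

\noindent$\bullet$ \textsl{$\tV$ is a conformal vertex algebra:}
For $M\in\Ind\cB$ the vertex operator $Y_M$ lies in $\Op(B,M;M)$, and we put $Y_{FM}=FY_M$. On $A\subset B$ the symbol of $Y_M$ is the unit constraint. Hence on $V=FA\subset\tV$ the operator $Y_{FM}$ is the given $V$-action, and in particular $Y_{FM}(\one,z)=\id$. The Jacobi identity holds by Proposition~\ref{prop:transport}\,(1). Setting $v=\one$ in \eqref{eq:six} shows that $Y_{FM}$ involves only integer powers of $z$ and no logarithms.

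By \eqref{eq:rules}, skew-symmetry and the derivative property of $Y_B$ say that its symbol satisfies
\begin{equation}\label{eq:skew}
 \varphi(z)=e^{zL^c_{-1}}\varphi(e^{\pi i}z)\circ c,\qquad\partial_z\varphi=\varphi\circ(L^c_{-1}\boxtimes\id).
\end{equation}
These equations are preserved by $F$. So $Y_{\tV}$ has both properties with respect to $L_{-1}^V+F(L^c_{-1})$, and the creation axiom follows. Thus $\tV$ is a vertex algebra and $FM$ is a weak module.

Let $e\colon A\to B$ be the $A$-module map with $e(\one)=\omega^c$. The operation $Y_M\circ(e\otimes\id)$ has symbol $L^c(z)\circ l$, so the modes of $F(e)\one$ on $FM$ are the $F(L_n^c)$. Therefore $\omega^V+F(e)\one$ is a conformal vector with the stated modes and central charge.

\smallskip\noindent$\bullet$ \textsl{Gradings:}
The weights of all $V$-modules have a common lower bound. By (R2), $FM=\bigoplus_sF(M^{[s]})$ is therefore grading-restricted for $M\in\cB$. If $F$ is good on $X=M^{[s]}$, then on $FX$ we have
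\[
 e^{2\pi iL_0}=F\big(\theta_X\,e^{2\pi iL_0^c}\big)=F\big(e^{2\pi iL_0^B}\big),
\]
and the real parts of the $L_0$-weights are at least $h(X)+\mathrm{Re}\,s$. The last number is the least real part of an $L_0^B$-weight on $X$. This proves the final claim of part 2. For $M=B$ it shows that $L_0$ is semisimple with integer eigenvalues, and that $F(B^{[s]})$ has positive weights for $s\ne0$. Since $F(B^{[0]})=V$, the VOA $\tV$ is of CFT type.

\smallskip\noindent$\bullet$ \textsl{$\tV$ is simple and self-dual:}
Let $\mathrm{pr}\colon B\to B^{[0]}=A$ be the projection, and let $J\ne0$ be an ideal of $\tV$. It is the direct sum of the $V$-modules $J_s=J\cap F(B^{[s]})$. Choose $s$ with $J_s\neq0$ and put $X=B^{[s]}$. Let $e_j\colon Y_j\boxtimes X\to A$ run over all coefficients of the symbols of $\mathrm{pr}\circ Y_B$ on $B\otimes X$, and let $X_0$ be the common kernel of the adjoint maps $X\to Y_j^*$. The ideal generated by $X_0$ is spanned by the vectors $b_{(n)}u$ with $b\in B$, $u\in X_0$, and these are killed by $\mathrm{pr}$. As $B$ is simple, $X_0=0$.

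Since $X$ has finite length, finitely many $e_j$ give an injection $X\to\bigoplus_jY_j^*$. The functor $F$ is exact and preserves duals, so some $F(e_j)$ is non-zero on $FY_j\boxtimes J_s$. By Lemma~\ref{lem:symbol}, $F(\mathrm{pr})\circ Y_{\tV}$ is non-zero on $\tV\otimes J_s$. Hence $J_0\ne0$. As $V$ is simple, $\one\in J$.

The $B^{[s]}$ are mutually orthogonal for the invariant form of $B$, and $(L_1^cb,a)=(b,L^c_{-1}a)=0$ for $a\in A$. So $\mathrm{pr}\circ L_1^c=0$. Together with $L_1V_1=0$ this gives $L_1\tV_1=0$. By \cite{Li1}, the simple VOA $\tV$ is self-dual.

\smallskip\noindent$\bullet$ \textsl{Weak modules:}
Let $N$ be any weak $\tV$-module. It is a weak $V$-module, so it lies in $\Ind\Rep V$, and $Y_N\in\Op(FB,N;N)$. By \eqref{eq:adj} there is a unique $Y_{IN}\in\Op(B,IN;IN)$ with
\begin{equation}\label{eq:IN}
 \varepsilon_N\circ FY_{IN}=Y_N\circ(\id\otimes\varepsilon_N).
\end{equation}
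By uniqueness it restricts to the given action of $A$. By \eqref{eq:IN} and Proposition~\ref{prop:transport}\,(2), the Jacobi identity for $Y_N$ implies the one for $Y_{IN}$. As before, only integer powers occur. So $IN$ is a weak $B$-module, and by (R1) it lies in $\Ind\cB$. Equation \eqref{eq:IN} says that $\varepsilon_N$ is a map of weak $\tV$-modules, and it is surjective because $F$ is dominant. We have shown:
\begin{equation}\label{eq:all}
 \text{every weak $\tV$-module is a union of quotients of modules $FM$ with $M\in\cB$.}
\end{equation}

\noindent$\bullet$ \textsl{$\tV$ is $C_2$-cofinite:}
Here we follow \cite{Li2,Mi1}. The functionals in the full dual $\tV^*$ on which all contragredient vertex operators are lower truncated form a weak module. This module contains every functional which vanishes on $C_2(\tV)$, because $a_{(-n)}b\in C_2(\tV)$ for $n\ge2$. By \eqref{eq:all}, $L_0$ acts locally finitely on it. So each such functional is supported in finitely many degrees, and the graded space $\tV/C_2(\tV)$ is finite-dimensional. This completes part 1. All $\tV$-modules now have finite length, so \eqref{eq:all} also gives dominance.

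\smallskip\noindent$\bullet$ \textsl{The functor is braided monoidal:}
Let $M,M_1,M_2\in\cB$ and $N\in\Rep\tV$. By \eqref{eq:adj} and \eqref{eq:IN}, adjunction restricts to $\Hom_B(M,IN)\cong\Hom_{\tV}(FM,N)$. By Proposition~\ref{prop:transport}\,(2), and by the form \eqref{eq:skew} of the derivative property, \eqref{eq:adj} restricts to a bijection between $B$-intertwining operators $M_1\otimes M_2\to IN\{z\}$ and $\tV$-intertwining operators $FM_1\otimes FM_2\to N\{z\}$. Combining these with (V1) for $\cB$, we see that $F\cY_{M_1,M_2}$ is a universal $\tV$-intertwining operator. This gives natural isomorphisms
\[
 FM_1\boxtimes_{\tV}FM_2\;\cong\;F(M_1\boxtimes_BM_2).
\]
They respect the unit because $FY_M=Y_{FM}$. They respect the braiding because, by \eqref{eq:rules}, $F$ commutes with passing from $\cY$ to $e^{zL_{-1}}\cY(v,e^{\pi i}z)u$. Finally, the associator is characterised by the equality of a product and an iterate of universal intertwining operators. Project this equality in $\cB$ to each eigenspace $M^{[s]}$ of the target $M$, and apply Proposition~\ref{prop:transport}\,(3). Each weight space of $FM$ meets only finitely many $F(M^{[s]})$, so we obtain the equality which characterises the associator of $\Rep\tV$.
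\end{proof}

\section{The vertex operator algebras $\cW_x$}\label{sec:W}

We now apply Theorem~\ref{thm:replace} to affine VOAs.

\subsection{Affine algebras at negative level}\label{sec:KL}

Roots have square length $2$, and $\Gamma=P/Q$. For rational $x>0$ put $\kappa=-1/x$, and let $V^x$ be the universal affine VOA of level $\kappa-h^\vee$. The Weyl module $\Delta_\lambda$ of dominant weight $\lambda$ and its simple quotient $L_\lambda$ have lowest conformal weight
\begin{equation}\label{eq:h}
 h_\lambda=-\tfrac x2(\lambda,\lambda+2\rho)\le0 .
\end{equation}
In particular $V^x$ has no singular vectors of positive weight, so it is simple and self-dual.

Let $\cC_x$ be the category of modules of finite length with composition factors $L_\lambda$. It is a vertex category \cite{KL,Zh,H2,McR}, and $\Ind\cC_x$ consists of all weak modules on which $\g[t]$ acts locally finitely \cite[Part\,I]{KL}. It is graded by the class of the $\g$-weights in $\Gamma$, and we write $\cC_x=\bigoplus_\gamma\cC_x^\gamma$. Let $G^{sc}$ be the simply connected group, and put $\cC_0=\Rep G^{sc}$. The statement used in the introduction is:
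\begin{itemize}
\item[(KL)] For each rational $x>0$ there is a braided tensor equivalence $\cC_x\cong\Rep G^{sc}_q$, $q=e^{-\pi ix}$, which sends $\Delta_\lambda$ to the Weyl module of highest weight $\lambda$.
\end{itemize}
This is the main theorem of \cite[Part\,IV]{KL}, see also \cite[Sec.\,7]{Ta}. It holds without restriction in type $A$, and in general when the denominator of $x$ is large enough. The restriction comes from the proof of rigidity, which is now known at all levels \cite{McR}. We do not reprove the equivalence at the remaining levels, and from here on we assume (KL).

The equivalence automatically preserves the standard twists. Indeed, their ratio is a tensor automorphism which is trivial on Weyl modules, and every object is a quotient of a sum of tensor products of Weyl modules \cite[Sec.\,31.2]{Lu}.

For a subgroup $D\subset\Gamma\times\Gamma^m$ put $\Lambda=Q^{\oplus m}$. Let $\cC_x(D)$ be the category of finite sums of $V^x\otimes V_\Lambda$-modules
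\[
 X\otimes V_{\Lambda+\delta},\qquad X\in\cC_x^\gamma,\quad(\gamma,\delta)\in D.
\]
It is a $D$-graded tensor subcategory of the Deligne product of $\cC_x$ and $\Rep V_\Lambda$, and so a vertex category \cite{CKM2}.

\subsection{The two moves}

\begin{proposition}\label{prop:period}
For $x\ge0$ and $D=\{(\gamma,\gamma)\mid\gamma\in\Gamma\}$ there is a braided tensor equivalence $\cC_{x+1}(D)\cong\cC_x$ which sends $\Delta_\lambda\otimes V_{Q+\lambda}$ to $\Delta_\lambda$. It preserves the twist in degree zero.
\end{proposition}

The proof is given in Appendix~\ref{app}. For the second move let $x<1$ and $x'=x/(1-x)$, so that $-1/x'=\kappa+1$. The VOA $V_Q$ contains the affine algebra at level one. The diagonal embedding and the coset construction give
\begin{equation}\label{eq:AB}
 A=V^{x'}\otimes V_\Lambda\;\subset\;B=V^x\otimes V_Q\otimes V_\Lambda
\end{equation}
as in Section~\ref{sec:replace}. For $D'\subset\Gamma\times\Gamma^m$ put $D=\{(\gamma,\gamma',\delta)\mid(\gamma+\gamma',\delta)\in D'\}$.

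\begin{proposition}\label{prop:coset}
The categories $\cA=\cC_{x'}(D')$ and $\cB=\cC_x(D)$ satisfy \textup{(R1)} and \textup{(R2)}.
\end{proposition}

\begin{proof}
Lattice VOAs are regular \cite{DLM}. So a weak $B$-module is a direct sum of modules $M\otimes V_{Q+\gamma'}\otimes V_{\Lambda+\delta}$ with $M$ a weak $V^x$-module. Suppose the diagonal $\g[t]$ acts locally finitely. Let $U$ be the top space of $V_{Q+\gamma'}$, which is a finite-dimensional $\g[t]$-module. Then $M\otimes U$ is locally finite, and hence so is the quotient $M$ of $M\otimes U\otimes U^*$. Thus $M\in\Ind\cC_x$. The condition on degrees holds by the definition of $D$. This proves (R1).

Now let $M\in\cB$. It is grading-restricted, so $\g[t]$ acts locally finitely and $M\in\Ind\cA$. By \eqref{eq:h} there is a constant $t_0$ with $h(X)\le t_0$ for all simple $X\in\cA$. Each simple subquotient of $M^{[s]}$ therefore contains a vector whose $L_0^B$-weight has real part at most $\mathrm{Re}\,s+t_0$. Since $M$ is grading-restricted, $\bigoplus_{\mathrm{Re}\,s\le t}M^{[s]}$ has finite length for every $t$. The simple subquotients of $B^{[0]}$ are of the form $L_\mu\otimes V_\Lambda$, so each contains a vector of $L^B_0$-weight $h_\mu\le0$. As $B$ is of CFT type, there is only one of them, and $B^{[0]}=A$.
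\end{proof}

\begin{theorem}\label{thm:euclid}
For every rational $x>0$ there are a strongly finite VOA $\cW_x$, a subgroup $D\subset\Gamma\times\Gamma^m$ containing the graph of a split injection $\sigma\colon\Gamma\to\Gamma^m$, and a dominant braided tensor functor
\[
 F_x\colon\cC_x(D)\longrightarrow\Rep\cW_x
\]
which is good on all objects of degree zero. One has $\cW_1=\CC$ and $\cW_{x+1}=\cW_x$.
\end{theorem}

\begin{proof}
Write $x=a/b$ in lowest terms. We use induction on $a+b$.

For $x=1$ take $D=\{(\gamma,\gamma)\}$, and compose the equivalence $\cC_1(D)\cong\Rep G^{sc}$ with the forgetful functor to $\Rep\CC$. This is good in degree zero by Proposition~\ref{prop:period} and \eqref{eq:h}.

For $x>1$ let $D',\sigma'$ belong to $x-1=(a-b)/b$. Put $D=\{(\gamma,\gamma,\delta)\mid(\gamma,\delta)\in D'\}$ and $\sigma=(\id,\sigma')$. Proposition~\ref{prop:period} gives $\cC_x(D)\cong\cC_{x-1}(D')$. In degree zero this equivalence preserves twists, and by \eqref{eq:h} it does not decrease $h(X)$. Let $F_x$ be its composite with $F_{x-1}$.

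For $x<1$ let $D',\sigma'$ belong to $x'=a/(b-a)$. Take $D$ as in Proposition~\ref{prop:coset} and $\sigma=(0,\sigma')$. If $M\in\cB$ has degree zero, so do all $M^{[s]}$, and this applies to $M=B$. Theorem~\ref{thm:replace} therefore applies to \eqref{eq:AB} and $F_{x'}$. It yields
\[
 \cW_x:=F_{x'}\big(V^x\otimes V_Q\otimes V_\Lambda\big)
\]
together with the functor $F_x$.
\end{proof}

\subsection{Central charge and character}

\begin{proposition}\label{prop:char}
For $x\in(0,1)$, formulas \eqref{eq:c} and \eqref{eq:ch} hold.
\end{proposition}

\begin{proof}
In the notation of \eqref{eq:chain} we have $a=p_k-p_{k-1}$, $\kappa=-p_k/a$ and $\kappa+1=-p_{k-1}/a$. The chain attached to $x'$ modulo $\ZZ$ is $p_0,\dots,p_{k-1}$. By the Sugawara formula, $c_B-c_A=r-h^\vee\dim\g/(\kappa(\kappa+1))$, and this gives \eqref{eq:c}.

For dominant $\lambda\in Q$ let $\chi_x(\lambda+\rho)$ be the character of the image under $F_x$ of the degree zero object given by $\Delta_\lambda$. Extend $\chi_x$ to a function on $\rho+Q$ which is antisymmetric under the Weyl group. Then $\chi_1=d$ and $\chi_{x+1}=\chi_x$. The affine character of $\Delta_{\nu-\rho}$ is $\qq^{|\nu|^2/2\kappa}\sum_w(-1)^we^{w\nu}$, divided by a denominator which does not depend on the level. Multiply it by the character $\eta^{-r}\sum_{\beta\in Q}\qq^{|\beta|^2/2}e^\beta$ of $V_Q$. This determines the class of each $(\Delta_{\nu-\rho}\otimes V_Q)^{[s]}$ in the Grothendieck group of $\cC_{x'}$, in the basis of Weyl modules. Since $F_{x'}$ is exact,
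\[
 \chi_x(\nu)=\eta^{-r}\sum_{\nu'\in\rho+Q}\qq^{\frac{|\nu|^2}{2\kappa}+\frac{|\nu'-\nu|^2}2-\frac{|\nu'|^2}{2(\kappa+1)}}\,\chi_{x'}(\nu').
\]
The exponent equals $|p_{k-1}\nu-p_k\nu'|^2/(2p_{k-1}p_k)$. Iterating, and setting $\nu=\rho$, gives \eqref{eq:ch}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:W}}\label{sec:proof}

Theorem~\ref{thm:euclid} describes $\Rep\cW_x$ up to invertible objects. In this section we remove that ambiguity. We abbreviate $\cW=\cW_x$, $F=F_x$ and $\cU=\Rep u_q(G)$, and we regard $\Rep G_q$ as a subcategory of $\cC_x$ which contains $\cC_x^0$.

\subsection{Invertible objects}

We need two standard constructions.

First, every pointed modular category is the module category of a simple, self-dual, $\NN$-graded lattice VOA. Indeed, its braiding is determined by a non-degenerate quadratic form \cite{JS}, and this is the discriminant form of a positive definite even lattice $L$ \cite{Ni}. Its twist is this form times a sign character $e^{2\pi i(\xi,-)}$, where $\xi\in L^*$ and $2\xi\in L$. Choose $\xi$ shortest in its coset, and shift the conformal vector of $V_L$ so that $e^\lambda$ has weight $\frac12|\lambda+\xi|^2-\frac12|\xi|^2$. The result is $\NN$-graded and self-dual, with the same braided category and the required twist \cite{DM,ALSW}.

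Second, let $U$ be a simple self-dual $C_2$-cofinite VOA such that $\Rep U$ is modular. Let $K$ be a group of invertible modules with trivial self-braiding and twist. Then $\bigoplus_{J\in K}J$ is again such a VOA. Its modules are the local modules in $\Rep U$, and induction is a ribbon functor on the centraliser of $K$ \cite{HKL,CKL,CKM1,LW2}.

\begin{lemma}\label{lem:cent}
\begin{enumerate}
\item The automorphism $\theta_{FX}\circ F(\theta_X)^{-1}$ is given by a character $D\to\{\pm1\}$.
\item Any $N\in\Rep\cW$ which has trivial monodromy with $FX$ for all $X$ of degree zero is a direct sum of invertible objects.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following fact about tensor categories. If $Y,Z\neq0$ and $f\boxtimes\id_Z=\id_Y\boxtimes g$ on $Y\boxtimes N\boxtimes Z$, then $f=\id_Y\boxtimes u$ and $g=u\boxtimes\id_Z$ for some $u\in\End(N)$. To see this, compose the mate $N\to Y^*\boxtimes Y\boxtimes N$ of $f$ with the projection to $((Y^*\boxtimes Y)/\one)\boxtimes N$. The composite vanishes after tensoring with $Z$, and hence vanishes.

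Let $X,X'$ be non-zero objects of opposite degrees. The automorphism in part 1 is monoidal and is trivial on $FX\boxtimes FX'$. By the fact above with $N=\one$, it is a scalar depending only on the degree, and so a character. Both twists are compatible with duals, so the character equals its inverse.

In part 2, $N$ has trivial monodromy with $FX\boxtimes FX'$. By the hexagon, the two monodromies acting on $FX\boxtimes N\boxtimes FX'$ are inverse to each other. So the monodromy of $FX$ with $N$ is $\id\boxtimes u$, where $u$ depends only on the degree of $X$. These $u$ form an action of the finite abelian group $D$ on $N$, and we may assume that $D$ acts by a character. Let $J\subset N$ be simple. Then $J\boxtimes J^*$ and $N\boxtimes J^*$ have trivial monodromy with all $FX$. They are transparent because $F$ is dominant, and so they are multiples of the unit. Hence $J$ is invertible and $N$ is a multiple of $J$.
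\end{proof}

\subsection{The ribbon equivalence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a lattice VOA $V_L$ whose braided category is the reverse of $\Rep V_\Lambda$, and label its simple modules $V_{L+\delta}$ by $\delta\in\Gamma^m$. Put $U_1=\cW\otimes V_L$. The two quadratic forms cancel on the diagonal, so by \cite{JS} the assignment
\[
 F_1(X)=F(X\otimes V_{\Lambda+\sigma(\gamma)})\otimes V_{L+\sigma(\gamma)},\qquad X\in\cC_x^\gamma,
\]
is a braided tensor functor $\cC_x\to\Rep U_1$. By Lemma~\ref{lem:cent}\,(1) it preserves the chosen twist up to a sign character of $\Gamma$. As $\sigma$ is split, this character extends to $\Gamma^m$, and we remove it by shifting the conformal vector of $V_L$. Now $F_1$ is a ribbon functor. Lemma~\ref{lem:cent}\,(2) remains true for $U_1$, since $\Rep V_L$ is pointed.

By that lemma, each $F_1(Z)$ with $Z\in\Rep\check G$ is a sum of invertible objects. The summands form a finite group $K$. They have trivial twist and centralise $F_1(\Rep G_q)$, so their self-braidings are $\pm1$. The sign $-1$ cannot occur, because high exterior powers of $Z$ vanish. Let $U_2$ be the extension of $U_1$ by $K$. Composing $F_1$ with induction gives a ribbon functor $\Rep G_q\to\Rep U_2$ which restricts to a fibre functor on $\Rep\check G$. By the universal property of \eqref{eq:small}, it factors through a ribbon functor
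\[
 F_2\colon\cU\longrightarrow\Rep U_2 .
\]

The functor $F_2$ is fully faithful. Indeed, for $X\in\cU$ let $X_0$ be the sum of the images of the maps $Y^*\boxtimes Y\boxtimes X\to X$ obtained from $c_{X,Y}c_{Y,X}-\id$, for $Y\in\cU$. Then $X/X_0$ is transparent, hence a multiple of the unit. By naturality, every morphism $F_2X\to\one$ kills $F_2X_0$. So $\Hom(X,\one)\cong\Hom(F_2X,\one)$, and rigidity gives the claim. Thus $\cU$ is a modular tensor subcategory of $\Rep U_2$ \cite[Sec.\,6.3]{EGNO}. By the non-semisimple version of M\"uger's theorem \cite{LW1},
\[
 \Rep U_2\;\cong\;\cU\boxtimes\cU'
\]
as ribbon categories, where the centraliser $\cU'$ is modular.

Let $N\in\cU'$. As a $U_1$-module it centralises $F_1(\cC_x^0)$, so it is a sum of invertible modules. These centralise $K$ because $N$ is local. Thus $N$ is a quotient of a sum of invertible induced modules, and $\cU'$ is pointed and semisimple. Choose a lattice VOA $V_{L'}$ whose ribbon category is the reverse of $\cU'$. Let $V$ be the extension of $U_2\otimes V_{L'}$ by the diagonal group of invertible objects in $\cU'\boxtimes\Rep V_{L'}$. This group is Lagrangian, so passing to local modules reduces these two factors to $\mathrm{Vect}$. Hence $\Rep V\cong\cU$.
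\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
By Theorem~\ref{thm:euclid} and Proposition~\ref{prop:char}, only non-rationality remains. One of $x$ and $x+1$ has odd numerator. For this one $q$ has even order, so $u_q(G^{sc})$ is modular, and it is not semisimple since $q^2\ne1$. If $\cW_x$ were rational, all the module categories in the preceding proof would be semisimple. This contradicts $\Rep V\cong\Rep u_q(G^{sc})$.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:period}}\label{app}

By (KL) we have to compare $\Rep G^{sc}_q$ and $\Rep G^{sc}_{-q}$, where $(-q)^{(\lambda,\mu)}=e^{-\pi i(\lambda,\mu)}q^{(\lambda,\mu)}$. We use the coproduct $\Delta E_i=E_i\otimes1+K_i\otimes E_i$ and $\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i$. All formulas below are identities in Lusztig's modified quantum group or its completed tensor square \cite{Lu}. It is therefore enough to check them for an indeterminate $q$.

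Choose a bicharacter $\epsilon\colon Q\times Q\to\{\pm1\}$ with $\epsilon(\alpha,\alpha)=(-1)^{(\alpha,\alpha)/2}$, so that $\epsilon(\alpha,\beta)\epsilon(\beta,\alpha)=(-1)^{(\alpha,\beta)}$. Extend it to a bicharacter $Q\times P\to\CC^\times$, and put $\epsilon^*(\alpha,\lambda)=(-1)^{(\alpha,\lambda)}\epsilon(\alpha,\lambda)$. For a module $M$ at $q$, let $M'$ be the same graded space with
\[
 E_i'=\epsilon(\alpha_i,\lambda)\,E_i,\qquad F_i'=\epsilon^*(\alpha_i,\lambda)^{-1}F_i\qquad\text{on }M_\lambda .
\]
With $n=(\alpha_i,\lambda)$ one finds $[E_i',F_j']=\delta_{ij}(-1)^{n-1}[n]_q=\delta_{ij}[n]_{-q}$ on $M_\lambda$. For orthogonal simple roots the generators still commute. In a cubic Serre relation the middle term acquires the relative sign $\epsilon(\alpha_i,\alpha_j)\epsilon(\alpha_j,\alpha_i)=-1$, which matches $[2]_{-q}=-[2]_q$. Divided powers change by non-zero constants. So $M\mapsto M'$ is a linear equivalence $\Rep G^{sc}_q\to\Rep G^{sc}_{-q}$ for every value of $q$, and it preserves Weyl modules.

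Fix representatives for $\Gamma$ in $P$, including $0$. For representatives $\lambda_0,\mu_0$ and $\alpha,\beta\in Q$ put $J(\lambda_0+\alpha,\mu_0+\beta)=\epsilon(\alpha,\mu_0+\beta)\,\epsilon^*(\beta,\lambda_0)$. Then
\begin{equation}\label{eq:J}
 J(\lambda+\alpha,\mu)=\epsilon(\alpha,\mu)J(\lambda,\mu),\qquad J(\lambda,\mu+\alpha)=\epsilon^*(\alpha,\lambda)J(\lambda,\mu).
\end{equation}
Comparing the two terms of $\Delta E_i$ and of $\Delta F_i$, these equations say exactly that multiplication by $J(\lambda,\mu)$ on $M_\lambda\otimes N_\mu$ is a module isomorphism $M'\otimes N'\to(M\otimes N)'$. By \eqref{eq:J}, the functions
\[
 \omega(\lambda,\mu,\nu)=\frac{J(\lambda,\mu)J(\lambda+\mu,\nu)}{J(\mu,\nu)J(\lambda,\mu+\nu)},\qquad
 \zeta(\lambda,\mu)=e^{-\pi i(\lambda,\mu)}\frac{J(\mu,\lambda)}{J(\lambda,\mu)}
\]
depend only on classes in $\Gamma$.

Transported through $J$, the associator at $-q$ becomes $\omega$. The braiding at $-q$ becomes $\zeta$ times the braiding at $q$. Indeed, both are module maps, both are triangular with respect to weights, and their diagonal parts agree. For simple $M,N$ and generic $q$, the unitriangular ratio fixes the tensor product of a highest and a lowest weight vector, taken in the appropriate order. This vector generates $M\otimes N$, so the ratio is the identity.

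Thus $\cC_{x+1}$ is $\cC_x$ modified by the abelian 3-cocycle $(\omega,\zeta)$ on $\Gamma$, whose quadratic form is $e^{-\pi i(\lambda,\lambda)}$. Passing to $\cC_{x+1}(D)$ multiplies this cocycle by that of $\Rep V_Q$, whose quadratic form is $e^{\pi i(\lambda,\lambda)}$. The product is an abelian coboundary \cite{JS}, which proves the equivalence. For $\lambda\in Q$ the number $(\lambda,\lambda+2\rho)$ is even, so the ribbon elements at $q$ and $-q$ agree in degree zero.\qed

\end{document}
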